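# Manton's geodesic approximation for abelian Higgs vortices holds for all time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Manton conjectured that slow vortices in the relativistic self-dual abelian Higgs model follow geodesics of their moduli space. For speeds of order $\varepsilon$, this was known on time intervals of order $1/\varepsilon$. We prove it on the whole time axis, for any number of vortices, every geodesic, and perturbations measured only in the energy norm. We also prove that every slow solution has asymptotic vortex velocities, and that these agree to leading order with those of the geodesic. In particular, right-angle scattering holds in the full field theory as a statement about $t\to\pm\infty$.

## 1. Introduction

### Setting

Identify $\mathbb R^2$ with $\mathbb C$ and write $\langle a,b\rangle=\operatorname{Re}\bar ab$. The $L^2$ norm and real inner product are $\|\cdot\|$ and $(\cdot,\cdot)$. A configuration $\psi=(\phi,A)$ consists of a complex function and a real one-form on $\mathbb R^2$. Put
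$$D_j=\partial_j-iA_j,\qquad \nabla_A=(D_1,D_2),\qquad B=\operatorname{curl}A,\qquad W=\tfrac12(1-|\phi|^2).$$
In temporal gauge, with $E=\partial_tA$, the self-dual abelian Higgs equations are
$$\partial_t^2\phi=\Delta_A\phi+W\phi,\qquad \partial_tE=(-\partial_2B,\partial_1B)+\langle i\phi,\nabla_A\phi\rangle,\qquad \operatorname{div}E=\langle i\phi,\partial_t\phi\rangle. \tag{1}$$

The Bogomolny defect is $\beta(\psi)=((D_1+iD_2)\phi,\ B-W)$. A *vortex* is a finite-energy configuration with $\beta=0$. Fix the degree $N\ge1$. By Taubes' theorem [JT], the map sending a vortex to the zeros $Z=(z_1,\dots,z_N)$ of $\phi$ identifies the moduli space $\mathcal M_N$ of vortices modulo gauge with the unordered $N$-tuples in $\mathbb C$. We compare tuples by
$$d(Z,Z')=\min_{\text{permutations }\varpi}\ \sum_j|z_j-z'_{\varpi(j)}|.$$
The space $\mathcal M_N$ carries the $L^2$ metric [Sa]. We represent a geodesic by a lift $\gamma(\tau)$ whose velocity is orthogonal to the gauge orbits (see §3).

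Let $\psi_*$ be the smooth radial $N$-vortex and $\mathcal C=\psi_*+H^1$. A *solution* means a solution of (1) with
$$\psi-\psi_*\in C(\mathbb R;H^2)\cap C^1(\mathbb R;H^1)\cap C^2(\mathbb R;L^2).$$
See [BM] for global existence. None of our constants depends on these higher norms. The conserved energy is
$$\pi N+\tfrac12\|\partial_t\psi\|^2+\tfrac12\|\beta\|^2.$$

Call a solution *$\varepsilon$-slow* if its energy is at most $\pi N+2\varepsilon^2$. For small $\varepsilon$, Lemma 3 gives a canonical vortex $\psi_0(t)$ within $C\varepsilon$ of $\psi(t)$ in covariant $H^1$. Its zeros $Z(t)$ are the vortex positions. We write $\Pi$ for the projection onto the zero modes at $\psi(t)$, defined in Lemma 2.

### Previous results

The geodesic approximation was proposed by Manton [Ma]; see [Z2, §1] for a recent account of the conjecture. It predicts right-angle scattering in head-on collisions [Ru, Sa]. The best rigorous results I know are the following.

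- Stuart [St] proved the approximation for $N=2$, also for nearly self-dual coupling, on times of order $1/\varepsilon$. Palvelev [Pa] extended the self-dual case to all $N$. Geevechi and Jerrard [GJ] treated vortex filaments, again on times of order $1/\varepsilon$.
- Gustafson and Sigal [GS] derived effective dynamics for widely separated vortices on long finite intervals.
- The stability inequalities of Halavati [Ha] and Zhao [Z1] imply that slow solutions stay near the set of vortices forever. They do not determine the motion along that set.
- Lührmann, Palacios, Pusateri, Schlag and Shahshahani [L+] proved asymptotic stability of a single vortex under localized equivariant perturbations.

None of these determines the outcome of a vortex collision as $t\to\infty$.

### New results

**Theorem A.** For every geodesic $\gamma$, the limits $v^\pm=\lim_{\tau\to\pm\infty}Z(\gamma(\tau))/\tau$ exist, and $\pi\sum_j|v_j^\pm|^2=\|\gamma'\|^2$.

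**Theorem B.** There is $\varepsilon_0(N)>0$ such that, for every $\varepsilon_0$-slow solution, the limits $V^\pm=\lim_{t\to\pm\infty}Z(t)/t$ exist.

**Theorem C (main theorem).** Let $\gamma$ be any unit-speed geodesic and let $\eta>0$. There is $\delta>0$ with the following property. If $0<\varepsilon\le\delta$ and a solution satisfies
$$\|\psi(0)-\gamma(0)\|+\varepsilon^{-1}\|\partial_t\psi(0)-\varepsilon\gamma'(0)\|+\varepsilon^{-1}\|\beta(\psi(0))\|\le\delta, \tag{2}$$
then **for all $t\in\mathbb R$**,
$$d\big(Z(t),Z(\gamma(\varepsilon t))\big)\le\eta(1+\varepsilon|t|),\qquad \|\beta\|+\|(1-\Pi)\partial_t\psi\|\le\eta\varepsilon. \tag{3}$$
In particular, $d(V^\pm,\varepsilon v^\pm)\le\eta\varepsilon$.

Manton's data $(\gamma(0),\varepsilon\gamma'(0))$ make the left side of (2) zero. The second bound in (3) says that radiation and internal oscillations never hold more than a small fraction of the excess energy. Linear growth in the first bound is unavoidable, since (2) allows a small relative change of speed. We do not claim that the radiation decays.

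**Right-angle scattering.** For $N=2$, the pairs $\{\pm\sqrt w\}$ with $w\in\mathbb R$ form the common fixed set of the isometries induced by $z\mapsto-z$ and $z\mapsto\bar z$. They therefore form a geodesic. By Theorem A, with a suitable orientation, $v^-=\{\pm v\}$ and $v^+=\{\pm iv\}$, where $v=(2\pi)^{-1/2}$. Every solution satisfying (2), symmetric or not, thus has incoming velocities $\pm\varepsilon v$ and outgoing velocities $\pm i\varepsilon v$, up to errors $\eta\varepsilon$.

### Method

We start from the key idea of Demoulini and Stuart [DS], who studied a Chern–Simons–Schrödinger system on a compact surface for bounded slow times. The linearized Bogomolny operator and the gauge condition combine into one complex-linear operator $\mathcal D_\psi$. This operator is surjective on a whole neighbourhood of the vortices. Projecting onto its kernel *at the actual solution* removes the large restoring force exactly.

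Here this construction is uniform over the noncompact moduli space. It handles the collision (§4) and removes the part of the stress that is linear in the radiation (§5).

After the collision, we show that the momentum beyond a line separating the vortices almost increases. Such monotonicity formulas go back to Martel, Merle and Tsai [MMT], and the way we combine them resembles Graf's vector field [Gr]. The obstacle is a cubic error of size $1/t$, which is not integrable. The new device (§6) is to choose the separating line by a maximization problem. Maximality forces the nearby energy to be small, which makes the error integrable. Jumps of the maximizer have the favourable sign.

Constants depend only on $N$ unless stated otherwise, and $\varepsilon$ is always small.

## 2. The Bogomolny structure

Write $\partial=\partial_1-i\partial_2$, $\bar\partial=\partial_1+i\partial_2$, $D=D_1-iD_2$ and $\bar D=D_1+iD_2$. Then $D\bar D=\Delta_A+B$ and $\bar DD=\Delta_A-B$. Identify a variation $(\delta\phi,\delta A)$ with $(\delta\phi,\delta A_2-i\delta A_1)\in\mathbb C^2$. Define
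$$\mathcal D(p,a)=(\bar Dp+\phi a,\ \partial a+\bar\phi p),\qquad \mathcal D^*(f,g)=(-Df+\phi g,\ -\bar\partial g+\bar\phi f),$$
$$\Gamma\big((u,\alpha),(p,a)\big)=(\alpha p+ua,\ \bar up),\qquad \Xi=\tfrac12(D\phi,\ B+W).$$
Expansion gives
$$\mathcal D_{\psi+\xi}=\mathcal D_\psi+\Gamma(\xi,\cdot),\qquad \beta(\psi+\xi)=\beta(\psi)+[\mathcal D_\psi\xi]+\tfrac12\Gamma(\xi,\xi). \tag{4}$$
Here $[\,\cdot\,]$ replaces the second entry by its real part. The discarded imaginary part is $\langle i\phi,\delta\phi\rangle-\operatorname{div}\delta A$.

With $\zeta=\partial_t\psi$, the system (1), including Gauss' law, becomes
$$\dot\beta=\mathcal D\zeta,\qquad \dot\zeta=-\mathcal D^*\beta. \tag{5}$$
The energy density, momentum density and $11$-component of the stress are
$$e=\tfrac12(|\zeta|^2+|\nabla_A\phi|^2+B^2+W^2),$$
$$v\cdot P=-\langle\zeta,(v\cdot\nabla_A\phi,\,vB)\rangle=-\langle\zeta,v\Xi\rangle+O(|v||\zeta||\beta|)\qquad(v\in\mathbb C),$$
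$$T=e-E_1^2-|D_2\phi|^2-W^2=\tfrac12|\zeta|^2-E_1^2+\langle\beta,\Xi\rangle.$$
They satisfy $|P|\le e$ and the usual conservation laws
$$\partial_te+\operatorname{div}P=0,\qquad \partial_tP_1+\partial_1T+\partial_2T_{12}=0,\qquad |T_{12}|\lesssim e.$$

At a vortex, $\mathcal D\Xi=0$ and the static energy density is $e_0=|\Xi|^2$.

**Lemma 1.** The following hold uniformly over all $N$-vortices in $\mathcal C$.

(a) $|\phi|\le1$ and $W+|\nabla_A\phi|\le Ce^{-c\operatorname{dist}(x,Z)}$. The unit disc about each zero carries energy at least $c$.

(b) For Lipschitz $f$,
$$\int fe_0=\pi\sum_jf(z_j)+O(\operatorname{Lip}f).$$
The error is $O(e^{-cL}\|\Delta f\|_\infty)$ if $\Delta f$ vanishes within distance $L$ of $Z$. The identity is exact for harmonic polynomials.

(c) Along a $C^1$ curve of vortices with velocity $n$, we have $e_0'+\operatorname{div}P_0=0$, where $v\cdot P_0=-\langle n,v\Xi\rangle$. The endpoints satisfy $d(Z,Z')\lesssim1+\int\|n\|$.

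(d) Two vortices satisfy $\|\Xi-\Xi'\|\lesssim\|\psi-\psi'\|$, and $Z$ is continuous for the $L^2$ distance.

*Proof.* We use the following facts from [JT]. The function $h=\log|\phi|^2$ is nonpositive, decays exponentially, and solves $\Delta h=e^h-1+4\pi\sum\delta_{z_j}$.

(a) Let $h_1$ be this function for one vortex at the origin. Then $\underline h=\sum_jh_1((x-z_j)/\sqrt N)$ satisfies $\Delta\underline h\ge e^{\underline h}-1+4\pi\sum\delta_{z_j}$. The maximum principle gives $\underline h\le h\le0$, which bounds $W$.

Local elliptic estimates for $\bar D\phi=0$ in Coulomb gauge bound $\nabla_A\phi$ uniformly. Hence $W\ge1/4$ on a disc of fixed radius about each zero. Interior estimates for $h$ give the decay of $|\nabla_A\phi|=\sqrt2\,|\nabla|\phi||$.

(b) The vortex equations give
$$e_0=\tfrac12(W-\Delta W)=\pi\sum_j\delta_{z_j}-\Delta(h/4+W/2).$$
Integrate against $f$ and use $|h|\le|\underline h|$. If $f$ is only Lipschitz, first mollify it at unit scale.

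(c) A vortex solves the static equations, so the first variation of its energy density in a direction $n$ is $-\operatorname{div}P_0$. The distance bound follows from (b) and Kantorovich duality:
$$d(Z,Z')=\sup_{\operatorname{Lip}f\le1}\ \sum_j\big(f(z_j)-f(z_j')\big).$$

(d) If $\psi'-\psi=(u,\alpha)$, then $\bar Du=-\alpha\phi'$ and $D'\phi'-D\phi=Du-\bar\alpha\phi'$. Also $\|Du\|^2=\|\bar Du\|^2+2\int B|u|^2$ and $|W'-W|\le|u|$. This proves the estimate.

Consequently $L^2$ convergence of vortices gives $L^1$ convergence of $e_0$. By (a) the zeros stay bounded, and by (a) and (b) their power sums converge. ∎

Let $\|(f,g)\|_A^2=\|\nabla_Af\|^2+\|\nabla g\|^2+\|(f,g)\|^2$, and write $H^1_A$ for $H^1$ with this norm. The diamagnetic and Ladyzhenskaya inequalities give
$$\|f\|_{L^4}^2\lesssim\|f\|\,\|\nabla_Af\|. \tag{6}$$
The next lemma is a uniform planar version of the construction in [DS, §3.3].

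**Lemma 2.** For $\psi\in\mathcal C$ with $\|\beta\|$ sufficiently small, the operators
$$G=(\mathcal D\mathcal D^*)^{-1},\qquad R=\mathcal D^*G,\qquad \Pi=1-R\mathcal D$$
exist, and $\Pi$ is the orthogonal projection onto $\ker\mathcal D$. Each of $G,R,R^*,\Pi$ is uniformly bounded $L^2\to H^1_A$ and $L^{4/3}\to L^2$. As operators on $L^2$, they are uniformly Lipschitz in $\psi$ for the $L^2$ distance. Moreover, $R:L^2\to H^1$ depends smoothly on $\psi\in\mathcal C$.

*Proof.* The energy bounds $\|B\|$ and $\|W\|$. Since $1=|\phi|^2+2W$, (6) gives
$$\|g\|^2\lesssim\|\nabla g\|^2+\|\phi g\|^2. \tag{7}$$
Write $\beta=(\beta_1,\beta_2)$. Integration by parts gives
$$\|\mathcal D^*(f,g)\|^2=\|\nabla_Af\|^2+\int\Big(\beta_2+\frac{1+|\phi|^2}2\Big)|f|^2+\|\nabla g\|^2+\|\phi g\|^2+2(f,\beta_1g). \tag{8}$$
For small $\|\beta\|$, this is at least $c\|(f,g)\|_A^2$. Similarly, (6) and $\|\nabla_Ap\|^2=\|\bar Dp\|^2+\int B|p|^2$ give $\|\xi\|_A\lesssim\|\mathcal D\xi\|+\|\xi\|$.

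By Lax–Milgram and elliptic regularity, $\mathcal D\mathcal D^*:H^2\to L^2$ is an isomorphism. It depends polynomially on $\psi$, which gives smoothness. The two estimates above, with $\mathcal DR=1$, $\mathcal D\Pi=0$ and $\mathcal D^*R^*=1-\Pi$, give the bounds into $H^1_A\subset L^4$. The bounds on $L^{4/3}$ follow by duality.

Finally, with $M=\Gamma(\psi-\psi',\cdot)$,
$$R-R'=-RMR'+\Pi M^*G',\qquad \Pi-\Pi'=-RM\Pi'-\Pi M^*R'^*. \tag{9}$$
The maps $M,M^*:L^4\to L^{4/3}$ have norm $O(\|\psi-\psi'\|)$, and $G=R^*R$. This proves the Lipschitz bounds. ∎

**Lemma 3.** An $\varepsilon$-slow solution has a $C^1$ decomposition $\psi=\psi_0+\xi$ in $\mathcal C$, where $\psi_0$ is a vortex. Marking the quantities of $\psi_0$ by a subscript $0$, and writing $\zeta_0=\partial_t\psi_0$, we have
$$\|\xi\|_A+\|\zeta_0\|+\|\Xi-\Xi_0\|+\|\sqrt e-\sqrt{e_0}\|\lesssim\varepsilon, \tag{10}$$
$$\mathcal D_0\xi=\beta-\tfrac12\Gamma(\xi,\xi),\qquad |\mathcal D_0\zeta_0|\lesssim|\xi|(|\zeta|+|\zeta_0|), \tag{11}$$
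$$d(Z(t),Z(t'))\lesssim1+\varepsilon|t-t'|. \tag{12}$$
If $\|f\|_{C^2}\lesssim1$ and $\nabla f$ vanishes within distance $L$ of $Z(t)$, then
$$\int fe=\pi\sum_jf(z_j)+O(\varepsilon^2+e^{-cL}). \tag{13}$$

*Proof.* Solve $\xi=R(\beta+\frac12\Gamma(\xi,\xi))$ by contraction in a ball of radius $C\varepsilon$ in $H^1_A$. The solution depends smoothly on $\psi$. By (4), $\beta(\psi-\xi)=0$.

Differentiating the fixed-point equation and using $R\dot\beta=(1-\Pi)\zeta$ gives $\|\dot\xi\|\lesssim\varepsilon+\varepsilon\|\dot\xi\|$. This bounds $\zeta_0$. The rest of (10) follows by expanding the fields about $\psi_0$.

The equation $\mathcal D\xi=\beta+\frac12\Gamma(\xi,\xi)$ and its time derivative give (11). Lemma 1(c) gives (12).

For (13), note that $e-e_0$ equals the first variation of $e_0$ in the direction $\xi$, plus $O(\varepsilon^2)$ in $L^1$. That variation is the divergence of a field bounded by $|\xi||\Xi_0|$. Now use Lemma 1(a) and (b). ∎

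## 3. Geodesics: proof of Theorem A

The tangent space of $\mathcal M_N$ is $\ker\mathcal D$, with the $L^2$ norm. A lifted geodesic is characterized by $\gamma'\in\ker\mathcal D$ and $\gamma''\perp\ker\mathcal D$. Differentiating $\mathcal D\gamma'=0$ gives
$$\gamma''=-R\,\Gamma(\gamma',\gamma'). \tag{14}$$
This is a smooth ODE on an open subset of $\mathcal C\times H^1$. Geodesics exist for all time, because $\|\gamma'\|$ is constant and $\|\gamma'\|_{H^1}\lesssim\|\gamma'\|(1+\|\gamma-\psi_*\|_{H^1})$.

Write $n=\gamma'=(p,a)$ and $\mathcal H=-\Delta+|\phi|^2$. Let $b$ be the second entry of $G\Gamma(n,n)$. By (8), $\mathcal Dn=0$ and $\mathcal D\Xi=0$, respectively,
$$\mathcal Hb=|p|^2,\qquad \mathcal Ha=\overline{D\phi}\,p,\qquad \mathcal HW=\tfrac12|D\phi|^2.$$
Thus, for each constant $v\in\mathbb C$, the function $b_v=b+\langle v,a\rangle+\frac12|v|^2W$ solves $\mathcal Hb_v=|p+\frac12vD\phi|^2$. The maximum principle gives $b_v\ge0$. Hence, almost everywhere and for every $v$,
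$$|p|^2+2Wb-2v\cdot P_0+|v|^2e_0=|p+\tfrac12vD\phi|^2+2Wb_v\ge|p+\tfrac12vD\phi|^2. \tag{15}$$

Next we claim the virial identity
$$\frac d{d\tau}\int x\cdot P_0=\int(|p|^2+2Wb). \tag{16}$$
The integral on the left is $-(n,z\Xi)$, where $z=x_1+ix_2$. Complex linearity gives $\mathcal D(z\Xi)=(0,2W)$, so $-(n',z\Xi)=\int2Wb$ by (14). Also $2\Xi'=(Dp-\bar a\phi,-2\langle\phi,p\rangle)$, and $\mathcal Dn=0$ yields
$$2(\bar p\,\Xi_1'+\bar a\,\Xi_2')=\partial|p|^2+\bar\partial(\bar a^2).$$
Therefore $-(n,z\Xi')=\int|p|^2$. To justify the unbounded weight, replace $z$ by compactly supported truncations with uniformly bounded gradients. After integration by parts only these gradients occur, multiplied by integrable functions, so dominated convergence applies.

For $\tau\ge1$, set $y=z/\tau$, $(\tilde p,\tilde a)=n+y\Xi$, and
$$K(\tau)=\|n+y\Xi\|^2=\|n\|^2-2\int y\cdot P_0+\int|y|^2e_0.$$
Lemma 1(c), (16), and (15) with $v=y$ give
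$$K'=-\frac2\tau\int\big(|p|^2+2Wb-2y\cdot P_0+|y|^2e_0\big)\le-\frac2\tau\|\tilde p\|^2.$$
Since $\mathcal H\tilde a=\overline{D\phi}\,\tilde p-2\tau^{-1}\bar\partial W$, (7) gives $\|\tilde a\|\lesssim\|\tilde p\|+1/\tau$. So $K'\le-2\theta K/\tau+C\tau^{-3}$ for some $\theta\in(0,1)$. It follows that
$$\|\gamma'+(z/\tau)\Xi\|\le C_\gamma\tau^{-\theta}. \tag{17}$$

For every $1$-Lipschitz $g$,
$$\Big|\frac d{d\tau}\int g(x/\tau)e_0\Big|\le\frac1\tau\int|P_0-ye_0|\lesssim\frac{\sqrt K}\tau,$$
which is integrable. By Lemma 1(b) and duality, $Z(\gamma(\tau))/\tau$ is Cauchy. Then (17) and Lemma 1 give
$$\|\gamma'\|^2=\lim\int|y|^2e_0=\pi\sum_j|v_j^+|^2.$$
Time reversal treats $\tau\to-\infty$. ∎

## 4. Bounded slow times

**Proposition 4.** Assume (2) with $\delta\le1/2$ and $\varepsilon$ small. Then the solution is $\varepsilon$-slow, and
$$\|\psi(t)-\gamma(\varepsilon t)\|+\varepsilon^{-1}\big(\|\zeta-\varepsilon\gamma'(\varepsilon t)\|+\|\beta\|+\|(1-\Pi)\zeta\|\big)\le Ce^{C\varepsilon|t|}(\delta+\varepsilon).$$

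*Proof.* Slowness is immediate. Put $n=\Pi\zeta$, $\nu=\zeta-n=R\dot\beta$, and $\mathcal R=\|\nu\|^2+\|\beta\|^2$. By Lemma 2, $\|n\|_{L^4}\lesssim\varepsilon$ and $\mathcal R(0)\lesssim\varepsilon^2\delta^2$.

As in [DS], the projection annihilates the force: $\Pi\dot\zeta=-\Pi\mathcal D^*\beta=0$. Hence (9) and $R^*n=0$ give
$$\dot n=\dot\Pi\zeta=-R\,\Gamma(n,n)+O_{L^2}(\varepsilon\|\nu\|). \tag{18}$$
Since $\mathcal R+\|n\|^2$ is conserved,
$$\dot{\mathcal R}=-(\zeta,\dot\Pi\zeta)=2(\nu,R\,\Gamma(\zeta,n))=2(\dot\beta,k)+O(\varepsilon\mathcal R),\qquad k=G\,\Gamma(n,n).$$
Lemma 2 and (18) give $\|k\|\lesssim\varepsilon^2$ and $\|\dot k\|\lesssim\varepsilon^3$. Thus
$$\Big|\frac d{dt}\big(\mathcal R-2(\beta,k)\big)\Big|\lesssim\varepsilon\mathcal R+\varepsilon^5.$$
Gronwall's inequality gives $\sqrt{\mathcal R}\lesssim e^{C\varepsilon|t|}\varepsilon(\delta+\varepsilon)$.

Now compare (18) with (14) in the slow time $\tau=\varepsilon t$. By Lemma 2, the quantity $q=\|\psi-\gamma\|+\|n/\varepsilon-\gamma'\|$ satisfies $|dq/d\tau|\lesssim q+\|\nu\|/\varepsilon$. A second use of Gronwall's inequality finishes the proof. ∎

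## 5. Positivity of the stress away from the vortices

Fix $\chi_0\in C_c^\infty(-1,1)$ with $\chi_0\ge0$ and $\int\chi_0=1$. Given $s$ and $\ell$, put
$$\chi(x)=\chi_0((x_1-s)/\ell),\qquad \Omega_k=\{|x_1-s|\le k\ell\}.$$

**Lemma 5.** Let the solution be $\varepsilon$-slow and let $\ell\ge\ell_0(N)$. Suppose $\Omega_4$ contains no point of $Z(t)$ for $t$ in a compact interval $J$. Set $m=\sup_J\int_{\Omega_4}(|\zeta|^2+|\beta|^2)$. Then, for every $y\in\mathbb R$,
$$\int_J\!\int\chi\,(T-2\varepsilon yP_1+\varepsilon^2y^2e)\ge-C(1+y^2)\Big[|J|\Big(m^{3/2}+\frac{\varepsilon^2}\ell\Big)+\varepsilon^2+\frac\varepsilon\ell\Big].$$

*Proof.* Write $f\simeq g$ if $\int\chi(f-g)=O(m^{3/2}+\varepsilon^2/\ell)$ at each time in $J$.

**Step 1: local bounds.** At a fixed time, evaluate gauge-invariant quantities in the gauge on $\Omega_4$ in which $\phi_0=r>0$. By Lemma 1(a), $r-1$, its gradient, and the connection of $\psi_0$ are $O(e^{-c\ell})$ in $L^2\cap L^\infty(\Omega_3)$. So on $\Omega_3$,
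$$\mathcal D_0=\mathcal D_{\rm vac}+O(e^{-c\ell}),\qquad \mathcal D_{\rm vac}(p,a)=(\bar\partial p+a,\ \partial a+p),\qquad \mathcal D_{\rm vac}^*\mathcal D_{\rm vac}=1-\Delta.$$
For $f$ supported in $\Omega_3$, this gives $\|f\|_{H^1}\lesssim\|\mathcal D_0f\|$ and $\|f\|\lesssim\|\mathcal D_0f\|_{H^{-1}}$.

Apply the first estimate to $\xi$ times a cutoff between $\Omega_2$ and $\Omega_3$. Apply the second to $\zeta_0$ times a cutoff between $\Omega_1$ and $\Omega_2$. Use (10), (11) and $L^{4/3}\subset H^{-1}$, and absorb the small terms. The result is
$$\|\xi\|_{H^1(\Omega_2)}\lesssim\kappa:=m^{1/2}+\varepsilon/\ell,\qquad \|\zeta_0\|_{L^2(\Omega_1)}\lesssim\kappa^2+\varepsilon/\ell. \tag{19}$$
Note that $\kappa\lesssim\varepsilon$ and $\kappa^3\lesssim m^{3/2}+\varepsilon^2/\ell$.

**Step 2: quadratic terms.** Let $u=u_1+iu_2$ and $\alpha=(\alpha_1,\alpha_2)$ be the scalar and real one-form parts of $\xi$. Put $p=\partial_t\phi$ and $q_j=\partial_ju-i\alpha_j$. The fields $D_j\phi$, $B$, $W$ differ from their values at $\psi_0$ by $q_j$, $\operatorname{curl}\alpha$, $-u_1$, up to $O(|\xi|^2+e^{-c\ell}|\xi|)$. Define
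$$e^q=\tfrac12\big(|\zeta|^2+|q_1|^2+|q_2|^2+(\operatorname{curl}\alpha)^2+u_1^2\big),$$
$$P^q=-\langle p,q_1\rangle-E_2\operatorname{curl}\alpha,\qquad T^q=e^q-E_1^2-|q_2|^2-u_1^2.$$
By (19) and the second formula for $T$,
$$\varepsilon^2e\simeq\varepsilon^2e^q,\qquad \varepsilon P_1\simeq\varepsilon P^q,\qquad T\simeq T^q+\langle\beta,\Xi_0\rangle.$$

The imaginary part of the second entry in (11), and Gauss' law, give
$$\operatorname{div}\alpha=ru_2,\qquad \operatorname{div}E=\operatorname{Im}p+O\big((|u|+e^{-c\ell})|p|\big).$$
We integrate by parts in space; a derivative falling on $\chi$ costs $O(\varepsilon^2/\ell)$. With no summation over $j$,
$$|q_j|^2\simeq|\partial_ju|^2+\alpha_j^2+2u_2\partial_j\alpha_j,\qquad (\operatorname{curl}\alpha)^2\simeq|\nabla\alpha|^2-u_2^2,$$
$$E_2\partial_2\alpha_1\simeq-\alpha_1\operatorname{Im}p-E_1\partial_1\alpha_1.$$
Put $\Lambda=|\zeta|^2-|\nabla\xi|^2-|\xi|^2$ and $\Lambda_1=E_1^2-|\nabla\alpha_1|^2-\alpha_1^2$. Substitution gives
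$$e^q\simeq|\zeta|^2-\tfrac12\Lambda,\qquad P^q\simeq-\langle\zeta,\partial_1\xi\rangle,$$
$$T^q\simeq\tfrac12\Lambda-\Lambda_1+|\partial_1u|^2+(\partial_1\alpha_2)^2+(\partial_2\alpha_2-u_2)^2\simeq\tfrac12\Lambda-\Lambda_1+|\partial_1\xi|^2.$$
Therefore, with the error multiplied by $1+y^2$,
$$T-2\varepsilon yP_1+\varepsilon^2y^2e\simeq|\partial_1\xi+\varepsilon y\zeta|^2+\tfrac12(1-\varepsilon^2y^2)\Lambda-\Lambda_1+\langle\beta,\Xi_0\rangle. \tag{20}$$
The first term is nonnegative. We show that the others are time derivatives, up to admissible errors.

**Step 3: the terms $\Lambda$ and $\Lambda_1$.** Let $L$ be either the identity or the projection onto the $\delta A_1$ component. Then $(\zeta,\chi L\xi)=O(\varepsilon^2)$. Differentiating in temporal gauge gives
$$\frac d{dt}(\zeta,\chi L\xi)=\int\chi|L\zeta|^2-(\zeta,\chi L\zeta_0)-(\beta,\mathcal D(\chi L\xi)).$$
Every term is gauge invariant. The middle one is an admissible error by (19). Up to admissible errors, (11) and (19) let us replace the last pairing by $(\mathcal D_{\rm vac}\xi,\mathcal D_{\rm vac}(\chi L\xi))$, and then by $\int\chi(|\nabla L\xi|^2+|L\xi|^2)$.

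Hence the time integrals of $\int\chi\Lambda$ and $\int\chi\Lambda_1$ are $O\big(\varepsilon^2+|J|(m^{3/2}+\varepsilon^2/\ell)\big)$.

**Step 4: the linear term.** Put $U=R(\chi\Xi_0)$, so that $\|U\|\lesssim e^{-c\ell}$. By (5),
$$(\beta,\chi\Xi_0)=(\mathcal D^*\beta,U)=-\frac d{dt}(\zeta,U)+(\zeta,\dot U).$$
The boundary terms are $O(\varepsilon/\ell)$. It remains to show $\|\dot U\|\lesssim\varepsilon/\ell$. Since $\|\dot R\|\lesssim\varepsilon$, it suffices to prove $\|\chi\dot\Xi_0\|\lesssim\varepsilon/\ell$.

Let $\omega=\dot\phi_0/\phi_0$ on $\Omega_3$. The linearized vortex equations $[\mathcal D_0\zeta_0]=0$ give $\zeta_0=(\omega\phi_0,-\bar\partial\omega)$ and $(-\Delta+r^2)\operatorname{Re}\omega=0$. Testing the latter with $\operatorname{Re}\omega$ times a squared cutoff gives $\|\operatorname{Re}\omega\|_{H^1(\Omega_1)}\lesssim\varepsilon/\ell$. Finally,
$$\dot\Xi_0=\big(\omega\,\Xi_{0,1}+\phi_0\,\partial\operatorname{Re}\omega,\ -r^2\operatorname{Re}\omega\big),$$
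where $\Xi_{0,1}$ is the first entry of $\Xi_0$. This has the required bound. Integrating (20) over $J$ proves the lemma. ∎

## 6. Choosing the separating line

Consider an $\varepsilon$-slow solution in the slow time $\tau=\varepsilon t$. By local conservation of energy, there is a $C^1$ function $F(\tau,s)$ with
$$F_s=-\int_{x_1>s}e,\qquad F_\tau=\varepsilon^{-1}\int_{x_1>s}P_1.$$
It is convex in $s$, and $|\nabla F|\le C$. The conservation laws give, in distributions,
$$(\partial_\tau+y\partial_s)^2F=\varepsilon^{-2}\int(T-2\varepsilon yP_1+\varepsilon^2y^2e)\big|_{x_1=s}\,dx_2. \tag{21}$$

For large $S$, set $\ell=S^{2/3}$ and $H=\max(1,\varepsilon\ell)$. Define
$$F^\flat(\tau,s)=\frac1H\int_0^H\!\!\int\chi_0(s')F(\tau+\tau',s+\ell s')\,ds'\,d\tau',$$
$$\mu(\tau,s)=\ell^{-1}\big[F^\flat(\tau,s+10\ell)+F^\flat(\tau,s-10\ell)-2F^\flat(\tau,s)\big].$$
Then $F^\flat\in C^2$ and $|F^\flat-F|\lesssim\ell$. The averaging interval $J$, in the time $t$, has length $\max(1/\varepsilon,\ell)$. Since $F_{ss}=\int e\,dx_2$,
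$$\frac1{|J|}\int_J\!\int_{\Omega_8}e\ \le\ \mu\ \le\ \frac{10}{|J|}\int_J\!\int_{\Omega_{11}}e. \tag{22}$$

**Lemma 6.** There is $\mu_0>0$ such that, for large $S$, wherever $\mu\le\mu_0$,
$$(\partial_\tau+y\partial_s)^2F^\flat\ge-C(1+y^2)\Big(\ell^{-2}+\mathbf 1_{\{\varepsilon\ell>1\}}\frac{\mu^{3/2}}{\varepsilon^2\ell}\Big).$$

*Proof.* By (22), at some time in $J$ the energy in $\Omega_8$ is at most $\mu$. For small $\mu_0$, Lemma 1(a) and (10) exclude points of $Z$ from $\Omega_7$ at that time. By (12), they move at most $C(1+H)\le\ell$ during $J$. So Lemma 5 applies, and with (21) it gives the lower bound
$$-C(1+y^2)\big(\ell^{-2}+\varepsilon^{-2}m^{3/2}\ell^{-1}\big).$$
If $\varepsilon\ell\le1$, use $m\le4\varepsilon^2$. Otherwise $|J|=\ell$, and $|P|\le e$ shows that the energy in $\Omega_4$ is at most $\mu$ throughout $J$. Then $m\le4\mu$. ∎

Given a closed interval $Y$, a point $w\in Y$, and numbers $\lambda>0$ and $k$, define
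$$M(\tau)=\max_{y\in Y}\Big[F(\tau,\tau y)+k\tau y-\tfrac12\lambda\tau(y-w)^2\Big],\qquad \sigma(S)=\frac{M(2S)-M(S)}S.$$
Define $M^\flat$ in the same way from $F^\flat$. Suppose $y$ is a maximizer for $M^\flat(\tau)$ and $y\pm10\ell/\tau\in Y$. Comparison with these two points gives
$$\mu(\tau,\tau y)\le100\lambda\ell/\tau. \tag{23}$$
Thus there is little energy near the maximizing line.

**Lemma 7.** Suppose $(\partial_\tau+y\partial_s)^2F^\flat(\tau,\tau y)\ge-KS^{-7/6}$ for all $\tau\in[S,4S]$ and all maximizers $y$ for $M^\flat(\tau)$. Then $M$ is within $C(1+K)S^{5/6}$ of a convex function on $[S,4S]$. In particular,
$$\sigma(2S)\ge\sigma(S)-C(1+K)S^{-1/6}. \tag{24}$$

*Proof.* For fixed $y$, the terms added to $F^\flat$ are linear in $\tau$. Hence $M^\flat+(K+1)S^{-7/6}\tau^2/2$ is touched from below at every interior point by a $C^2$ function with positive second derivative there. Subtracting an affine function therefore never produces an interior maximum, so this function is convex. It differs from $M$ by $O(\ell+(1+K)S^{5/6})$. ∎

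### Proof of Theorem B

Fix $\varepsilon=\varepsilon_0$. Take $Y=\mathbb R$, $k=0$, $\lambda\ge1$, and any $w$. Maximizers satisfy $|y-w|\le C/\lambda$, so $M$ is Lipschitz. By (23), $\mu\le100\lambda S^{-1/3}$ at the maximizers for $M^\flat$. For large $S$, Lemma 6 therefore verifies the hypothesis of Lemma 7, with $K=K(\varepsilon,\lambda,w)$.

By (24), the bounded sequence $\sigma(2^n)$ converges to some $\sigma_\infty$. Hence the functions $2^{-n}M(2^n\tau)$ converge to $\sigma_\infty\tau$ at $\tau=1,2,4$. They are within $o(1)$ of convex functions on $[1,4]$, so they converge uniformly there. Thus $M(\tau)/\tau$ converges.

Since $F$ is Lipschitz, $|M(\tau)-F(\tau,\tau w)|\le C\tau/\lambda$. As $\lambda$ is arbitrary, $F(\tau,\tau w)/\tau$ converges for every $w$, and locally uniformly. Taking two derivatives in $w$, we find that $\int g(x_1/\tau)e\,dx$ converges for every $g\in C_c^\infty(\mathbb R)$. By Lemma 1(b) and (10), this integral equals
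$$\pi\sum_jg(\operatorname{Re}z_j/\tau)+O(\varepsilon\|g\|_\infty)+o(1).$$

The tuples $Z/\tau$ are bounded by (12). For any two limit points, the counting measures of their first coordinates differ by at most $C\varepsilon$ in total variation. These measures are integer valued, so they coincide if $\varepsilon_0$ is small. The same argument applies in every direction, so the two limit points coincide. Time reversal gives $V^-$. ∎

### Almost monotonicity of momentum

**Proposition 8.** Fix $w\in\mathbb R$ and $0<\rho\le1$, and let constants depend also on these. Let $\varepsilon$ be small and $\tau_1$ large. Suppose that, for $\tau\in[\tau_1,\tau_2]$, no point of $Z$ lies in $\{|x_1-w\tau|<4\rho\tau\}$. Then $Q(\tau)=\varepsilon^{-1}\int_{x_1>w\tau}P_1$ satisfies
$$Q(\tau_2)\ge Q(\tau_1)-C(\varepsilon+\tau_1^{-1/6}),$$
with $C$ independent of $\tau_2$.

*Proof.* Let $k$ be $\pi$ times the number of vortices to the right of the line $x_1=w\tau$. This number is constant on $[\tau_1,\tau_2]$.

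By (12), there is $\theta>0$, with $\theta|w|\le\rho$, such that for each $\tau\in[\tau_1,\tau_2]$ the fixed strip $\Omega=\{|x_1-w\tau|\le2\rho\tau\}$ stays at distance at least $\rho\tau$ from $Z$ during $[\tau,(1+\theta)\tau]$. At those times, and for $|s-w\tau|\le2\rho\tau$, Lemmas 1 and 3 give
$$\int_\Omega e+|F_s+k|\lesssim\varepsilon^2+e^{-c\tau},\qquad \varepsilon^{-1}\int_\Omega|P|\lesssim\varepsilon+e^{-c\tau}. \tag{25}$$
The last bound uses $|P|\lesssim|\zeta|\sqrt e$.

*Comparable times.* Apply Lemma 5 with $y=0$, $s=w\tau$, width $\rho\tau/2$ in place of $\ell$, and $m\le4\varepsilon^2$. By (21), the $\chi$-average of $F_\tau$ decreases by at most $C(\varepsilon+1/\tau)$ between $\tau$ and any $\tau'\in[\tau,(1+\theta)\tau]$. By (25), this average differs from $Q$ by $O(\varepsilon+1/\tau)$. A bounded number of iterations gives, within $[\tau_1,\tau_2]$,
$$Q(\tau')\ge Q(\tau)-C(\varepsilon+1/\tau)\qquad(\tau\le\tau'\le4\tau). \tag{26}$$
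We may therefore assume $\tau_2>4\tau_1$.

*Distant times.* Define $M$ with this $k$, with $Y=[w-\rho,w+\rho]$, and with $\lambda=\varepsilon^{3/2}$. We verify the hypothesis of Lemma 7 on any $[S,4S]\subset[\tau_1,\tau_2]$, with $K$ independent of $\varepsilon$. Since $S$ is large, $H\le\theta S$ and $20\ell\le\rho S$.

- If $\varepsilon\ell\le1$, then (22) and (25) give $\mu(\tau,\tau y)\le\mu_0$ for all $y\in Y$. Lemma 6 gives the lower bound $-CS^{-4/3}$.
- If $\varepsilon\ell>1$, then $e^{-c\tau}\lesssim\varepsilon^2$, so $|F^\flat_s+k|\lesssim\varepsilon^2$ on $\tau Y$. Every maximizer then satisfies $|y-w|\lesssim\varepsilon^2/\lambda=\varepsilon^{1/2}$, and (23) applies. It gives $\mu\lesssim\varepsilon^{3/2}S^{-1/3}$. Lemma 6 gives the lower bound $-C(S^{-4/3}+\varepsilon^{1/4}S^{-7/6})$.

Let $S_*$ be the largest number of the form $2^n\tau_1$ with $2S_*\le\tau_2$. Summing (24) gives
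$$\sigma(S_*)\ge\sigma(\tau_1)-C\tau_1^{-1/6}.$$

By (25), for every $y\in Y$ the expression maximized in $M$ has $\tau$-derivative $Q(\tau)+O(\varepsilon+1/\tau)$. So $\sigma(S)$ is the mean of $Q$ over $[S,2S]$, up to $O(\varepsilon+1/S)$. Now (26) gives
$$\sigma(\tau_1)\ge Q(\tau_1)-C(\varepsilon+1/\tau_1),\qquad Q(\tau_2)\ge\sigma(S_*)-C(\varepsilon+1/\tau_1).$$
Combining the last three inequalities proves the proposition. ∎

The $O(\varepsilon)$ errors occur only at the two ends. They are not summed over the dyadic intervals, which is why $\tau_2$ is unrestricted.

## 7. Proof of Theorem C

By time reversal it suffices to treat $t\ge0$. Constants may now depend on $\gamma$.

**The comparison velocity.** Let $\mathcal V$ be the set of entries of $v^+$; repeated entries are allowed. For $i=1,2$, let $\mathcal V_i$ be the set of their $i$-th coordinates. Choose $0<\rho\le1$ so that distinct elements of each $\mathcal V_i$ differ by at least $10\rho$.

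Let $X_i(\tau,x)$ be the element of $\mathcal V_i$ nearest to $x_i/\tau$, and put $X=X_1+iX_2$. Then $X=v$ on the disc $|x-\tau v|<5\rho\tau$, for each $v\in\mathcal V$.

Each $X_i$ is a nondecreasing step function of $x_i/\tau$, and total momentum is conserved. Hence $\varepsilon^{-1}\int X\cdot P$ is a constant plus a nonnegative combination of finitely many quantities $Q$ as in Proposition 8. They are taken in the two coordinate directions, with $w$ ranging over the midpoints of consecutive elements of $\mathcal V_i$.

Define
$$\mathcal E(\tau)=\|\varepsilon^{-1}\zeta+X\Xi_0\|^2+\varepsilon^{-2}\|\beta\|^2,\qquad h(\tau)=d\big(Z(\tau/\varepsilon),\tau v^+\big).$$

**The starting time.** Let $\vartheta>0$ be small. By Theorem A, (17) and Lemma 1(a), we can choose $\tau_0\ge\vartheta^{-12}$ such that, for $\tau\ge\tau_0$,
$$d\big(Z(\gamma(\tau)),\tau v^+\big)\le\vartheta\tau,\qquad \|\gamma'+X\,\Xi(\gamma)\|\le\vartheta. \tag{27}$$
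By Proposition 4, Lemma 1(d) and (10), we can then choose $\delta\le\vartheta^2$ so small that (3) holds for $0\le\varepsilon t\le\tau_0$, and
$$h(\tau_0)\le2\vartheta\tau_0,\qquad \mathcal E(\tau_0)\le4\vartheta^2.$$

**The bootstrap.** Suppose $h(\tau)\le\rho\tau$ on an interval $[\tau_0,\tau_1]$. Each vortex is then within $\rho\tau$ of its assigned point $\tau v_j^+$, so Proposition 8 applies to all the lines above. Expanding the square and using Lemma 1 and (10),
$$\mathcal E=\varepsilon^{-2}(\|\zeta\|^2+\|\beta\|^2)-2\varepsilon^{-1}\int X\cdot P+\pi\sum_j|v_j^+|^2+O(\varepsilon+1/\tau).$$
The first term is conserved. Therefore
$$\mathcal E(\tau)\le\mathcal E(\tau_0)+C(\varepsilon+\tau_0^{-1/6})\le C\vartheta^2. \tag{28}$$
The formula for $P$, with $e_0=|\Xi_0|^2$ and (10), now gives
$$\int|\varepsilon^{-1}P-Xe|\lesssim\sqrt{\mathcal E}+\varepsilon\lesssim\vartheta.$$

Let $f(\tau,x)=\min(\operatorname{dist}(x,\tau\mathcal V),2\rho\tau)$. On the discs $|x-\tau v|<2\rho\tau$ we have $f_\tau+X\cdot\nabla f=0$. Outside them this expression equals $2\rho$, and the energy there is $O(\varepsilon^2+e^{-c\tau})$. Hence
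$$\frac d{d\tau}\int fe=\int(f_\tau+X\cdot\nabla f)e+\int\nabla f\cdot(\varepsilon^{-1}P-Xe)\le C\vartheta.$$
By Lemma 1(b) and (10), $\int fe=\pi h(\tau)+O(1+\varepsilon\tau)$. Integration gives
$$h(\tau)\le C\vartheta\tau, \tag{29}$$
with $C$ independent of $\vartheta$, $\varepsilon$ and $\tau_1$. If $C\vartheta<\rho$, this strictly improves the bootstrap assumption. Since $h$ is continuous, (28) and (29) hold for all $\tau\ge\tau_0$.

**Conclusion.** For $\vartheta$ small in terms of $\eta$, (27) and (29) give the first bound in (3).

For the second, let $\tilde X$ be $X$ mollified in space at unit scale. Since $\mathcal D_0\Xi_0=0$, and the jumps of $X$ are at distance at least $4\rho\tau$ from the vortices,
$$\|(X-\tilde X)\Xi_0\|+\|\mathcal D(\tilde X\Xi_0)\|\lesssim\varepsilon+e^{-c\tau}.$$
Because $1-\Pi=R\mathcal D$, the same bound holds for $\|(1-\Pi)(X\Xi_0)\|$. With (28), this gives
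$$\|\beta\|+\|(1-\Pi)\zeta\|\le C\vartheta\varepsilon\le\eta\varepsilon.$$

Finally, divide the first bound in (3) by $|t|$ and let $t\to\pm\infty$. Theorems A and B give $d(V^\pm,\varepsilon v^\pm)\le\eta\varepsilon$. ∎
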